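\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{Isometric orbit equivalence of Bernoulli shifts on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $r\geq 4$, the Bernoulli shifts with base $[0,1]$ of the free group $F_r$ and of the free product $(\Z/2\Z)^{*2r}$ are isometrically orbit equivalent. This answers a question posed by Bencs, Hru\v{s}kov\'a and T\'oth in every rank other than $2$ and $3$.

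The reason is an isomorphism theorem. On a regular tree of degree at least $8$, the invariant Schreier decoration or proper edge coloring, taken together with an independent iid field, is equivariantly isomorphic to an iid field. For balanced orientations and perfect matchings, we prove this in every degree greater than $2$.
\end{abstract}

\section{Introduction}

Consider two probability-measure-preserving actions of groups with fixed finite generating sets. They are \emph{isometrically orbit equivalent} if some measure-preserving bijection maps almost every orbit of the first onto an orbit of the second, preserving the word metric. Equivalently, their Schreier graphings are isomorphic. With their standard generators, the groups $F_r$ and $W_{2r}=(\Z/2\Z)^{*2r}$ have the same Cayley graph, the $2r$-regular tree $T_{2r}$. We prove that the graphings of their Bernoulli shifts coincide as well.

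\begin{theorem}\label{thm:oe}
For every $r\geq4$, the Bernoulli shifts $F_r\acts[0,1]^{F_r}$ and $W_{2r}\acts[0,1]^{W_{2r}}$ are isometrically orbit equivalent.
\end{theorem}

Here $[0,1]$ carries the Lebesgue measure. Whether such an equivalence exists was asked by Bencs, Hru\v{s}kov\'a and T\'oth \cite[Sections 6.2 and 7]{BHT}, following discussions with Joseph. For $r=1$ it does not, since the Bernoulli shift of $\Z$ has no measurable perfect matching. Our method does not reach $r=2$ and $r=3$.

Bowen \cite{Bowen} proved that these two shifts are orbit equivalent, by an argument that gives no control of distances. Isometric orbit equivalence is far more restrictive. Joseph \cite{Joseph} showed that if a Cayley graph has countable automorphism group, then the graphing of the Bernoulli shift determines both the group and the action. He also constructed non-conjugate isometrically orbit equivalent actions of free groups, in which one of the actions is not mixing. Theorem~\ref{thm:oe} shows that on trees, rigidity fails between Bernoulli shifts themselves.

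We deduce the theorem from a statement about random decorations of the tree. Let $S$ be a set of $d$ letters with an involution $s\mapsto s^{-1}$, and let $\Gamma_S=\langle S\mid ss^{-1}=1,\ s\in S\rangle$. These are the groups with Cayley graph $T_d$. An \emph{$S$-diagram} labels the half-edges of $T_d$ so that every letter occurs once at every vertex, and the two halves of every edge have inverse letters. If all letters are self-inverse, this is a proper edge $d$-coloring, and if none is, it is a Schreier decoration. There is a unique $\Aut(T_d)$-invariant random $S$-diagram. We call an invariant process \emph{stably Bernoulli} if its product with an iid $[0,1]$-valued field is $\Aut(T_d)$-equivariantly isomorphic to that field.

\begin{theorem}\label{thm:diagram}
Suppose that $d\geq8$, or that $d\geq6$ and $S$ has at least two self-inverse letters. Then the invariant $S$-diagram is stably Bernoulli. Consequently, the graphing of $\Gamma_S\acts[0,1]^{\Gamma_S}$ is isomorphic to the Bernoulli graphing of $T_d$.
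\end{theorem}

A stably Bernoulli process is a factor of iid, but more is required: all the information that the factor map discards has to form an iid field independent of the output. For processes on $\Z$ this is supplied by Ornstein theory, which is not available on trees; see \cite{Lyons}. Diagrams are also far from the weakly dependent regime, because the labels outside any finite set determine those inside.

\smallskip

The proof has three parts. The first concerns $k$-factors, that is, $k$-regular spanning subgraphs, and balanced orientations, in which all in- and outdegrees are equal. The perfect matching of $T_d$ is a factor of iid by Lyons and Nazarov \cite{LN}, and the balanced orientation is one by \cite{BHT}. We strengthen both results.

\begin{theorem}\label{thm:flows}
Let $d\geq3$. The invariant $k$-factor of $T_d$ is stably Bernoulli for $1\leq k\leq d-1$. If $d$ is even, so is the invariant balanced orientation.
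\end{theorem}

We realize the decoration as the optimal one for Gaussian edge weights, using the message-passing construction of Aldous \cite{Aldous}; see also Enriquez, Liu, M\'enard and Perchet \cite{ELMP} for optimal matchings on locally finite trees. The independent complement is then obtained by subtracting a F\"ollmer drift \cite{Follmer} from a Brownian motion. Drifts given by conditional expectations were used to construct factors of iid for the Ising model by Nam, Sly and Zhang \cite{NSZ}, where the sharp threshold was recently found in \cite{OpenAI}.

The second part concerns diagrams with defects. Let $\mu_\lambda$ be the Markov chain in which every vertex still sees every letter once, but an edge whose letters are not inverse is allowed and has weight $\lambda$.

\begin{theorem}\label{thm:defects}
Let $|S|=d\geq3$ and $0<a<b\leq1$. After multiplication by iid fields, $\mu_a$ and $\mu_b$ are isomorphic by a map that changes the letter of a given half-edge with probability at most $C_d\,b^{1/5}$.
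\end{theorem}

As a by-product, this settles questions of Lyons \cite[Section 2]{Lyons} and of \cite[Section 7]{BHT}.

\begin{corollary}\label{cor:fiid}
The invariant $S$-diagram is a factor of iid whenever $|S|\geq3$.
\end{corollary}

The factor map is a limit of isomorphisms, but such a limit need not be invertible. The third part of the proof deals with this. We split the alphabet in two and re-encode the halves alternately, so that one half recovers its discarded information while the other barely moves. Each half needs three letters, which is the source of the restriction on $d$.

Section~\ref{sec:basics} collects definitions and elementary isomorphisms. Theorem~\ref{thm:flows} is proved in Section~\ref{sec:flows}, and Theorem~\ref{thm:defects} and Corollary~\ref{cor:fiid} in Section~\ref{sec:defects}. They are combined in Section~\ref{sec:diagrams} to give Theorems~\ref{thm:diagram} and~\ref{thm:oe}. We close with open questions in Section~\ref{sec:open}.

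\section{Notation and basics}\label{sec:basics}

\subsection{Processes on trees}

A \emph{half-edge} $h$ is a vertex together with an incident edge, and $\bar h$ is the other half of that edge. Deleting the edge leaves the \emph{near side} of $h$, which contains its vertex, and the \emph{far side}. We fix a root $o$.

A \emph{process} is a random labelling of $T_d$ with $\Aut(T_d)$-invariant law. Processes considered together are always jointly invariant. For two labellings of half-edges, put $\dist(Z,Z')=\Prob(Z_h\neq Z'_h)$. We often use the Mass Transport Principle \cite[Chapter 8]{LP}: under an equivariant rule for sending non-negative mass between vertices, the expected mass leaving $o$ equals the expected mass arriving.

A finite-valued process $Z$ on half-edges is \emph{Markov} if for each $h$, the two sides of $h$ are conditionally independent given $Z_h$. The probability of a pattern $z$ at the vertices of a finite subtree is then
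\begin{equation}\label{eq:markov}
\prod_v\Prob(Z\text{ agrees with }z\text{ at }v)\prod_{\{h,\bar h\}}J(z_h,z_{\bar h}),
\qquad J(x,y)=\frac{\Prob(Z_h=x,\ Z_{\bar h}=y)}{\Prob(Z_h=x)\,\Prob(Z_{\bar h}=y)},
\end{equation}
where the products run over the vertices and edges of the subtree.

Suppose that a type of decoration is defined by prescribing the multiset of letters at each vertex and requiring inverse letters on each edge, where inverse letters have equal multiplicity. Examples are $S$-diagrams, $k$-factors and balanced orientations. The compact stabilizer of $o$ acts transitively on the decorations of such a type. So there is just one invariant law on them. It is obtained by extending the decoration outwards uniformly at random, and it is Markov.

\subsection{Stable isomorphisms}

An \emph{isomorphism} of processes is an equivariant measure-preserving bijection, defined up to null sets. The null sets can be taken to be invariant \cite[Appendix B]{Zimmer}. The letters $B$ and $U$ denote iid uniform labels on the vertices. We freely split such a field into countably many independent copies, called \emph{layers}.

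A \emph{stable isomorphism} from $Z$ to $Z'$ is an isomorphism $(Z,B)\to(Z',B')$, where $B$ is independent of $Z$ and $B'$ of $Z'$. Its \emph{displacement} is $\dist(Z,Z')$. Displacement is subadditive under composition.

\begin{lemma}\label{lem:absorb}
Let $I$ be a countable $\Aut(T_d)$-set with an equivariant map to the non-empty finite sets of vertices. Let $(Z,N)$ be a process in which the variables $N=(N_i)_{i\in I}$ take values in a standard Borel space and are conditionally independent given $Z$. Then there is a stable isomorphism from $(Z,N)$ to $Z$ that fixes $Z$.
\end{lemma}

\begin{proof}
Split $B$ into $B_1$ and $B_2$. Assign each $i$ to the vertex of its finite set with the least $B_1$-label. When the tree is rooted at $v$, the labels $B_1$ order the children of every vertex, and this gives $v$ an equivariant enumeration of $I$. Encode $B_2(v)$ and the resulting list of the $N_i$ assigned to $v$ as a real number. Given $(Z,B_1)$, these numbers are independent and have no atoms. Applying their conditional distribution functions turns them, invertibly, into uniform iid labels independent of $(Z,B_1)$.
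\end{proof}

The labels $B_1$ also orient every edge and order the half-edges at every vertex. So the lemma applies to data that need such choices in order to be written down, for instance an antisymmetric field on half-edges.

\subsection{Forests and cuts}

A \emph{$k$-forest} is a process $H$ that selects at each vertex some disjoint $k$-element sets of half-edges, called \emph{nodes}, and selects some edges with both halves in nodes, called \emph{links}. A half-edge that lies in a node but not in a link is \emph{loose}. Attach a copy of a fixed rooted $(k-1)$-ary tree to every loose half-edge. The nodes, links and added trees form the \emph{completion} of $H$, all of whose components are copies of $T_k$.

Given a process $Z$ on $T_k$, put independent copies of it on these components and keep only the labels of the original half-edges. We call the result $Z^H$. Half-edges outside the nodes get the label $*$. If $Z$ is a factor of iid by a map $\phi$, we can produce $Z^H$ by applying $\phi$ to iid labels $U$ on the nodes and further independent labels on the added trees. We denote this version by $\phi^H(U)$.

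\begin{lemma}\label{lem:forest}
Let $Z$ be a Markov process on $T_k$, and let $\phi$ be the first coordinate of an isomorphism from an iid field to $(Z,B)$. There is a stable isomorphism from $(H,U)$ to $(H,Z^H)$ that fixes $H$ and satisfies $Z^H=\phi^H(U)$. In particular, $H$ and $(H,Z^H)$ are stably isomorphic.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:absorb} to produce iid labels on the added trees, and apply the given isomorphism on each component of the completion. The output consists of $Z^H$, new iid labels, and the values of $Z$ on the added trees. By the Markov property, the added trees are conditionally independent given $(H,Z^H)$. So Lemma~\ref{lem:absorb} absorbs them and the new labels.
\end{proof}

\begin{lemma}\label{lem:continuity}
Let $\phi$ be a finite-valued factor of iid on $T_k$, and let $\delta>0$. There is an $\eta>0$ with the following property. Let $H$ and $H'$ be $k$-forests with one node per vertex, each of them independent of $U$, where $H$ has no loose half-edges. If their nodes or links at $o$ differ with probability less than $\eta$, then $\dist(\phi^H(U),\phi^{H'}(U))<\delta$.
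\end{lemma}

\begin{proof}
Approximate $\phi$ at a vertex, with error probability $\delta/3$, by a rule of finite radius. If $\eta$ is small, then with probability greater than $1-\delta/3$ this rule receives the same input in both forests.
\end{proof}

For a Markov process $Z$ on $T_d$, let $Z^\varepsilon$ denote $Z^H$, where $H$ is the $d$-forest in which the edges are links independently with probability $1-\varepsilon$. We do not record $H$ in $Z^\varepsilon$. Its law is given by \eqref{eq:markov} with $(1-\varepsilon)J+\varepsilon$ in place of $J$.

\begin{lemma}\label{lem:cut}
If $Z$ is Markov and stably Bernoulli, then there are stable isomorphisms from $Z$ to $Z^\varepsilon$ whose displacement tends to $0$ with $\varepsilon$.
\end{lemma}

\begin{proof}
Identify $(Z,B)$ with an iid field so that $Z=\phi(U)$, where $U$ is the first layer. Produce $H$ from the other layers by Lemma~\ref{lem:absorb}, and apply Lemma~\ref{lem:forest}. This gives $(H,Z^\varepsilon)$ with $Z^\varepsilon=\phi^H(U)$, which is close to $Z$ by Lemma~\ref{lem:continuity}. In the joint law of $(H,Z^\varepsilon)$, a link contributes the factor $(1-\varepsilon)J$ to \eqref{eq:markov} and any other edge contributes $\varepsilon$. So the links are conditionally independent given $Z^\varepsilon$, and Lemma~\ref{lem:absorb} absorbs them.
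\end{proof}

\subsection{Connection to graphings}\label{subsec:graphings}

The \emph{Bernoulli graphing} of $T_d$ is the probability space of rooted isomorphism classes of $(T_d,o,B)$, two classes being adjacent if they differ by moving the root to a neighbor. Let $X$ be the invariant $S$-diagram, independent of $B$. A rooted diagram identifies the tree with $\Gamma_S$. So the rooted isomorphism classes of $(T_d,o,X,B)$ form the space $[0,1]^{\Gamma_S}$, and moving the root is the shift by a generator. An isomorphism from $(X,B)$ to an iid field descends to rooted isomorphism classes and commutes with moving the root. Hence the second assertion of Theorem~\ref{thm:diagram} follows from the first.

\section{Factors and balanced orientations}\label{sec:flows}

We treat both cases of Theorem~\ref{thm:flows} together. Put $\tau=1$ for $k$-factors, and put $\tau=-1$ and $k=d/2$ for balanced orientations. In this section, a \emph{field} is a real function on half-edges with $f_{\bar h}=\tau f_h$. It is a \emph{circulation} if its values at each vertex sum to $0$. The decorations in question are the $\pm1$-valued fields with exactly $k$ plus signs at each vertex.

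\subsection{The optimal decoration}

\begin{lemma}\label{lem:rde}
There is a probability measure $\nu$ on $\R$ with the following property. If $z_1,\dots,z_{d-1}\sim\nu$ and $w_1,\dots,w_{d-1}\sim N(0,1)$ are independent, then the $k$-th largest of the numbers $w_i-\tau z_i$ has law $\nu$.
\end{lemma}

\begin{proof}
Let $\Psi(p)=\Prob(\mathrm{Bin}(d-1,p)\geq k)$. Set $\Theta(p)=\Psi(1-p)$ if $\tau=1$, and $\Theta=\Psi$ if $\tau=-1$. Writing $q(x)=\nu((x,\infty))$ and $\varphi$ for the Gaussian density, we have to solve
\begin{equation}\label{eq:rde}
q(x)=\Theta\big((q*\varphi)(-\tau x)\big).
\end{equation}

Since $\Psi'$ is proportional to $p^{k-1}(1-p)^{d-1-k}$, the function $\log|\Theta'|$ has negative second derivative. So the Schwarzian derivative $(\log|\Theta'|)''-\frac12((\log|\Theta'|)')^2$ is negative. This property passes to $\Theta_2=\Theta\circ\Theta$, and says that $(\Theta_2')^{-1/2}$ is strictly convex. Moreover, $\Theta_2$ fixes $0$ and $1$ and has derivative $0$ at both. Hence $\Theta_2(p)-p$ first decreases, then increases, then decreases. It has a single zero $p^*$ in $(0,1)$, and $\Theta_2'(p^*)>1$. It follows that $\Theta(p^*)=p^*$ and $|\Theta'(p^*)|>1$.

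Modify the recursion by replacing its output with the nearest point of $[-n,n]$. By Schauder's theorem the modified recursion has a fixed point $\nu_n$, which we can take symmetric if $\tau=-1$. Its tail $q_n$ satisfies \eqref{eq:rde} for $|x|<n$. Along a subsequence, $q_n$ converges to a non-increasing solution $q$ of \eqref{eq:rde} on $\R$. If $\tau=1$, the limits $q(-\infty)$ and $q(\infty)$ are exchanged by $\Theta$. If $\tau=-1$, they are fixed by $\Theta$ and sum to $1$. So either they are $1$ and $0$, as desired, or $q\equiv p^*$.

Suppose that $q\equiv p^*$. Choose $1<\Lambda<|\Theta'(p^*)|$, and $R$ with $\Lambda e^{-\pi^2/8R^2}>1$. Differentiating \eqref{eq:rde} shows that for large $n$ in the subsequence, $\nu_n$ has a positive density $f$ on $[-R,R]$ that satisfies
\[f(x)\geq\Lambda\int_{-R}^R\varphi(-\tau x-y)f(y)\,dy.\]
Let $c(x)=\cos(\pi x/2R)$. Comparison with Brownian motion killed at $\pm R$ gives $\int_{-R}^Rc(x)\varphi(x-y)\,dx\geq e^{-\pi^2/8R^2}c(y)$ for $|y|\leq R$. Integrating the last display against $c$ therefore gives $\int_{-R}^R cf>\int_{-R}^R cf$, a contradiction.
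\end{proof}

Let $w$ be a field of standard Gaussians, independent on different edges. We couple it with \emph{messages} $(z_h)$ such that
\begin{equation}\label{eq:messages}
\begin{gathered}
a_h:=w_h-\tau z_{\bar h},\\
z_h=\text{the $k$-th largest of the $a_{h'}$ with $h'\neq h$ at the vertex of $h$}.
\end{gathered}
\end{equation}
On a finite subtree, take the incoming boundary messages to be iid with law $\nu$ and independent of the weights of the edges meeting the subtree, and compute the other messages from \eqref{eq:messages}. By Lemma~\ref{lem:rde} these laws are consistent, so they define a process $(w,z)$.

Put $g_h=a_h-z_h=w_h-z_h-\tau z_{\bar h}$ and $\sigma_h=\operatorname{sign}g_h$. Then $g$ is a field. The numbers $a_h$ at a vertex are almost surely distinct, and $g_h>0$ exactly for the $k$ largest of them. So $\sigma$ is the invariant decoration.

On the half-edges at the vertices of a finite subtree, $\sigma$ is the unique admissible sign pattern that maximizes
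\begin{equation}\label{eq:objective}
\sum_{\text{inner edges }\{h,\bar h\}}w_h\sigma_h\ +\sum_{\text{boundary half-edges }h}(w_h-\tau z_{\bar h})\sigma_h.
\end{equation}
Indeed, by induction from the boundary, changing $\sigma_h$ from $-1$ to $1$ changes the optimal contribution of the edge and its far side by $2a_h$, and that of the near side by $-2z_h$.

\begin{lemma}\label{lem:optimal}
If $f$ is a square-integrable circulation, jointly invariant with $(w,z)$, and $\sigma f\geq0$, then $\E[f_hw_h]\geq0$. Moreover, $\sigma$ is a function of $w$.
\end{lemma}

\begin{proof}
Write the $k$-th and $(k+1)$-th largest of the $a_h$ at $v$ as $y_v+\gamma_v$ and $y_v-\gamma_v$, and call these two half-edges \emph{middle}. For $h$ at $v$, we have $z_h=y_v-\sigma_h\gamma_v$. Also $|g_h|\geq2\gamma_v$, with equality exactly if $h$ is middle. If $v'$ is the vertex of $\bar h$, it follows that
\[w_h=y_v+\tau y_{v'}+\sigma_hs_h,\qquad\text{where }s_h=|g_h|-\gamma_v-\gamma_{v'}\geq0.\]
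Call the edge \emph{tight} if $s_h=0$. Both halves of a tight edge are middle.

Let $y^n_v$ be the point of $[-n,n]$ nearest to $y_v$. Then $y_v^n+\tau y_{v'}^n=\theta_n(y_v+\tau y_{v'})$ with $0\leq\theta_n\leq1$ and $\theta_n\to1$. Since $f$ is a circulation, invariance gives $\E[f_hy_v^n]=0$ and $\E[\tau f_hy^n_{v'}]=0$. Thus $\E[\theta_nf_hw_h]=\E[\theta_n|f_h|s_h]$, and by Fatou's lemma,
\begin{equation}\label{eq:slack}
\E[f_hw_h]\geq\E[|f_h|s_h]\geq0.
\end{equation}

Now let $\sigma'$ be a conditionally independent copy of $\sigma$ given $w$, and take $f=\sigma-\sigma'$. Then $\E[f_hw_h]=0$, so $f$ is supported on tight edges. A vertex meets at most two tight edges, and it cannot meet exactly one edge in the support of a circulation. So to prove that $\sigma=\sigma'$, it suffices to exclude bi-infinite tight paths.

Suppose that $h_0$ lies on such a path, and let $(h_n)_{n\in\Z}$ be the consecutive half-edges of the path that point in the direction of $h_0$. Conditionally on this event, $(z_{h_n})$ is stationary by mass transport. By the ergodic theorem, the empirical distributions of $(z_{h_{2n}})_{n>0}$ and of $(z_{h_{2n}})_{n<0}$ converge to the same probability measure on $\R$.

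Let $\mathcal D$ consist of the weights of all edges other than the edge $e$ of $h_0$, and of all $z_h$ such that $e$ does not lie within the near side of $h$. Then $w_{h_0}$ is independent of $\mathcal D$. If $h$ and $h'$ are the two middle half-edges at a vertex, then $z_h=a_{h'}$. Therefore $\mathcal D$ determines the only possible path, as well as $z_{h_n}$ for $n\leq0$. The same identity gives $z_{h_{n+1}}=\tau(w_{h_n}-z_{h_n})$. So for $n>0$, the message $z_{h_{2n}}$ is $-w_{h_0}$ plus a function of $\mathcal D$. Changing $w_{h_0}$ thus translates one limiting distribution and fixes the other. Given $\mathcal D$, they agree for at most one value of $w_{h_0}$, so the event has probability $0$.
\end{proof}

\subsection{An independent complement}

\begin{proof}[Proof of Theorem~\ref{thm:flows}]
Using independent Brownian bridges, extend $w$ to a field of Brownian motions $(w(t))_{0\leq t\leq1}$ with $w(1)=w$. Let $\mathcal F_t$ be generated by $\sigma$ and $(w(s))_{s\leq t}$, and put
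\[u(t)=\frac{\E[w(1)-w(t)\mid\mathcal F_t]}{1-t},\qquad 0\leq t<1.\]
This is an $(\mathcal F_t)$-martingale, because $(w(1)-w(t))/(1-t)$ is a martingale in the larger filtration that also reveals $w(1)$.

We claim that $u(t)$ is a circulation and that $\sigma u(t)\geq0$. Fix a finite subtree, and condition on its incoming messages, on $\sigma$ at its vertices, and on $(w(s))_{s\leq t}$. The increments $w(1)-w(t)$ on the edges meeting the subtree are then iid centered Gaussians conditioned on the maximizer of \eqref{eq:objective}. The maximizer does not change if we add the same constant to all $w_h$ at one vertex. So the sum of the increments at that vertex has conditional mean $0$. Nor does it change if we increase one $\sigma_hw_h$, so $\sigma_h(w_h(1)-w_h(t))$ has non-negative conditional mean. Averaging over the incoming messages and exhausting the tree proves the claim.

In particular, $\E|u_h(t)|=\E[\sigma_hu_h(0)]$ does not depend on $t$. So $\sqrt{1-t}\,u_h(t)$ tends to $0$ in $L^1$. It is bounded in $L^4$, being a conditional expectation of a standard Gaussian. Hence
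\begin{equation}\label{eq:boundary}
(1-t)\,\E[u_h(t)^2]\to0\qquad\text{as }t\to1.
\end{equation}

Define $W(t)=w(t)-\int_0^tu(s)\,ds$. This is a continuous $(\mathcal F_t)$-martingale with the same covariations as $w$. By L\'evy's characterization it is a field of independent $(\mathcal F_t)$-Brownian motions, so it is independent of $\sigma$. By Lemma~\ref{lem:optimal}, $(\sigma,W)$ is an equivariant function of $w(\cdot)$. We show that it also determines $w(\cdot)$.

Let $\bar u(t)=\E[u(t)\mid\sigma,W]$. The increments of $W$ after time $t$ are independent of $\mathcal F_t$, so $\bar u(t)$ is $\mathcal F_t$-measurable. It is also a circulation with $\sigma\bar u(t)\geq0$. We now fix a half-edge and omit it from the notation. For $s\leq t$, the martingale property gives
\[\E[u(t)u(s)]=\E[u(s)^2],\qquad \E[\bar u(t)u(s)]=\E[u(t)\bar u(s)]=\E[\bar u(s)^2].\]
Also $u(t)-\bar u(t)$ is orthogonal to $W(t)$, and $\E[u(t)w(t)]=0$ by the definition of $u$. Therefore
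\begin{align*}
\int_0^t\E\big[(u(s)-\bar u(s))^2\big]\,ds&=\E\big[(u(t)-\bar u(t))w(t)\big]=-\E[\bar u(t)w(t)]\\
&=(1-t)\,\E[\bar u(t)^2]-\E[\bar u(t)w(1)].
\end{align*}
The last expectation is non-negative by Lemma~\ref{lem:optimal}. By \eqref{eq:boundary}, we get $u(s)=\bar u(s)$ for almost all $s$. So $w(\cdot)$ is isomorphic to $(\sigma,W)$. Lemma~\ref{lem:absorb}, applied to both Brownian fields, finishes the proof.
\end{proof}

\section{Diagrams with defects}\label{sec:defects}

Let $|S|=d\geq3$. A \emph{configuration} $\omega$ labels the half-edges at each vertex bijectively by $S$. An edge, or either of its halves $h$, is \emph{proper} if $\omega_{\bar h}=\omega_h^{-1}$. Otherwise the edge is a \emph{defect}. For $0<\lambda\leq1$, let $\mu_\lambda$ be the Markov process under which the probability of a pattern on a finite subtree is proportional to $\lambda$ raised to the number of defects. Put $p=1/(1+(d-1)\lambda)$. Given the near side of $h$, the letter $\omega_{\bar h}$ is $\omega_h^{-1}$ with probability $p$, and is each other letter with probability $\lambda p$.

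We prove Theorem~\ref{thm:defects} by running a Markov dynamics that has law $\mu_\lambda$ at time $\lambda$.

\subsection{From dynamics to isomorphisms}

A \emph{move} $m$ permutes the half-edges at each vertex of a finite subtree non-trivially and fixes all other half-edges. We write $m\ni v$ if $v$ is in this subtree, and $|m|$ for its number of vertices. Consider an equivariant family of rates $c_m(\lambda,\omega)\geq0$, for $\lambda\in[a,b]$. We assume that each rate is piecewise continuous in $\lambda$ and \emph{local}, meaning that it depends on finitely many vertices. The generator is
\[Lf(\omega)=\sum_mc_m(\lambda,\omega)\big(f(m\omega)-f(\omega)\big).\]
The \emph{reversed rates} are given by $c^*_{m^{-1}}(\lambda,m\omega)=\lambda^{-j}c_m(\lambda,\omega)$, where $j$ is the net number of defects that $m$ creates in $\omega$. Their generator is $L^*$. We call rates \emph{tame} if there is a $K$ such that
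\begin{equation}\label{eq:tame}
\sum_{m\ni o}|m|\,c_m(\lambda,\omega)\leq K\qquad\text{and}\qquad\sum_m|m|\,|c_m(\lambda,\omega)-c_m(\lambda,\omega')|\leq K
\end{equation}
for all $\lambda$ and all configurations $\omega,\omega'$ that differ at one vertex.

\begin{lemma}\label{lem:dynamics}
Suppose that $c$ and $c^*$ are tame, and that $\frac{d}{d\lambda}\mu_\lambda(f)=\mu_\lambda(Lf)$ for all local $f$. Then there is a stable isomorphism from $\mu_a$ to $\mu_b$ with displacement at most $\int_a^b\mu_\lambda\big(\sum_{m\ni o}c_m\big)\,d\lambda$.
\end{lemma}

\begin{proof}
\emph{Construction of the dynamics.} Take $\omega(a)\sim\mu_a$ and independent unit-intensity Poisson processes $N_m$ on $[a,b]\times[0,K]$. An \emph{$n$-solution} is a path $\omega(\cdot)$ that applies the move $m$ at time $\lambda$ exactly when $|m|\leq n$ and $N_m$ has a point $(\lambda,x)$ with $x\leq c_m(\lambda,\omega(\lambda-))$. We require it to be jointly invariant with $N$, and adapted to a filtration in which $N$ is Poisson. For finite $n$, the system has finite range and the usual graphical construction gives a solution \cite{Liggett}.

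For jointly invariant configurations $\omega$ and $\omega'$, we have
\[\E\sum_{m\ni o}|c_m(\lambda,\omega)-c_m(\lambda,\omega')|\leq K\,\Prob(\omega\text{ and }\omega'\text{ differ at }o).\]
To see this, switch the vertices from $\omega$ to $\omega'$ at iid uniform times. For every $m$, let each vertex send the absolute change it causes in $c_m$ to every vertex of $m$. Then apply mass transport and \eqref{eq:tame}.

Given an $n$-solution and an $n'$-solution with $n\leq n'\leq\infty$, let $\Delta(\lambda)$ be the probability that they have differed at $o$ by time $\lambda$. We obtain $\Delta(\lambda)\leq\int_a^\lambda(K\Delta+2K/n)$. By Gronwall's inequality, the $n$-solutions converge. By the same estimate, their limit is an $\infty$-solution and is the only one. It is an equivariant function of $(\omega(a),N)$, and it is Markov in time. In the same way, $c^*$ defines a path $\omega^*(\cdot)$ that runs backwards in time from $\omega^*(b)\sim\mu_b$.

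\smallskip
\emph{The two paths have the same law.} Fix local functions $f$ and $g$, and let $L^n,L^{*n}$ be the generators restricted to moves with $|m|\leq n$. Let $F_\lambda(\omega)$ be the expectation of $f$ at time $b$ under $L^n$, started from $\omega$ at time $\lambda$. Let $G_\lambda(\omega)$ be the corresponding expectation of $g$ at time $a$ under $L^{*n}$. As these systems have finite range, $F_\lambda$ and $G_\lambda$ have summable single-vertex oscillations, and $\partial_\lambda F=-L^nF$ and $\partial_\lambda G=L^{*n}G$. By \eqref{eq:tame}, our hypothesis on $\frac d{d\lambda}\mu_\lambda$ extends to such functions. The change of variables $\omega\mapsto m\omega$ gives $\mu_\lambda(L(FG))=\mu_\lambda(G\,LF)-\mu_\lambda(F\,L^*G)$. Hence
\begin{equation}\label{eq:duality}
\frac d{d\lambda}\mu_\lambda(F_\lambda G_\lambda)=\mu_\lambda\big(G\,(L-L^n)F\big)-\mu_\lambda\big(F\,(L^*-L^{*n})G\big).
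\end{equation}
Run the $L^n$-dynamics from $\omega$ and from $m\omega$ with the same noise, and let $\pi(m,v)$ be the probability that they differ at $v$ at time $b$. By \eqref{eq:tame}, $\sum_v\pi(m,v)\leq e^K|m|$. Mass transport gives
\[\mu_\lambda\Big(\sum_{|m|>n}c_m\,\pi(m,o)\Big)\leq e^K\mu_\lambda\Big(\sum_{m\ni o,\ |m|>n}c_m\Big)\leq\frac{Ke^K}n.\]
Since $f$ is local, the first term on the right of \eqref{eq:duality} is $O(1/n)$. So is the second, by symmetry. Integrating and letting $n\to\infty$ shows that $(\omega(a),\omega(b))$ and $(\omega^*(a),\omega^*(b))$ have the same law. The argument applies to every subinterval. Thus both paths have marginals $\mu_\lambda$ and the same two-time distributions. Being Markov, they have the same law.

\smallskip
\emph{Absorbing the noise.} For each $m$, replace the points of $N_m$ above the graph of $\lambda\mapsto c_m(\lambda,\omega(\lambda-))$ by those of an independent copy. Resample the heights of the other points uniformly below the graph. The graph is predictable, so the new point processes have the same deterministic compensators as the old ones. They are therefore independent Poisson processes, independent of $\omega(a)$. The path is a solution for the new noise too, so by uniqueness it has the same joint law with the new noise as with the old. This shows that the $N_m$ are conditionally independent given the path.

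By Lemma~\ref{lem:absorb}, $(\omega(a),N)$ is stably isomorphic both to $\omega(a)$ and to the path, by maps that fix $\omega(a)$. Likewise, the path is stably isomorphic to $\omega(b)$ by a map that fixes $\omega(b)$. The displacement of the composition is $\dist(\omega(a),\omega(b))$, which is at most the expected number of moves at $o$.
\end{proof}

\subsection{Rays}

The following is a version of Kempe chains. Let $(h,t)$ be a half-edge and a letter with $\omega_{\bar h}\neq t^{-1}$. Its \emph{successor} is $(h',\omega_{\bar h})$, where $h'$ is the half-edge labelled $t^{-1}$ at the vertex of $\bar h$. A pair is determined by its successor. The \emph{ray} from $(h_1,t_1)=(h,t)$ is the sequence $(h_j,t_j)$ of successors, stopped at the first $j\geq2$ for which $h_j$ is not proper. To \emph{flip $n$ steps} is to exchange the letters of $\bar h_j$ and $h_{j+1}$ for all $j\leq n$. Afterwards $\bar h_j$ carries $t_j^{-1}$ and $h_{j+1}$ carries $t_{j+1}$, so $h_2,\dots,h_n$ remain proper.

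Let $M_{h,t}$ be the following random flip, which is modelled on Wolff's cluster update \cite{Wolff}. Flip the first step. After $n$ steps, stop if $h_{n+1}$ was not proper, and otherwise take another step with probability $1-\lambda$. Define
\[\eta_{h,t}=\1_{\{\omega_h\neq t\}}\big(\lambda^{-1}\1_{\{\omega_{\bar h}=t^{-1}\}}-\1_{\{h\text{ proper}\}}\big).\]

\begin{lemma}\label{lem:wolff}
Let $f$ be local, and let $g$ be a bounded function of the near side of $h$ that vanishes when $\omega_h=t$. Then
\[\mu_\lambda(g\,\eta_{h,t}f)=\mu_\lambda\big(g\1_{\{h\text{ proper}\}}(M_{h,t}f-f)\big)=-\lambda^{-1}\mu_\lambda\big(g\1_{\{\omega_{\bar h}=t^{-1}\}}(M_{h,\omega_h}f-f)\big).\]
\end{lemma}

\begin{proof}
For $s\neq t$, we claim that $M_{h,t}$ carries the law of the far side given $\omega_{\bar h}=s^{-1}$ to its law given $\omega_{\bar h}=t^{-1}$. The first exchange produces the right law at the vertex of $\bar h$, and changes the letter of $h_2$ from $t^{-1}$ to $s^{-1}$. At $\bar h_2$, the probabilities $(p,\lambda p)$ of the letters $(t,s)$ then have to become $(\lambda p,p)$. This is achieved by turning $t$ into $s$ with probability $1-\lambda$, which is what the flip does. The claim follows by induction on the depth.

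Let $F_x$ be the conditional expectation of $f$ given the near side and $\omega_{\bar h}=x^{-1}$. By the claim, each of the three expressions equals $p\,\mu_\lambda\big(g(F_t-F_{\omega_h})\big)$.
\end{proof}

In any configuration, at most $d^2n$ flips of $n$ steps change a given vertex. Hence the lemma shows that $\sum_{h,t}\mu_\lambda(g_{h,t}\eta_{h,t}f)$ converges absolutely for uniformly bounded near-side functions $g_{h,t}$. This justifies the rearrangements below.

Let $\xi$ be the indicator that the edge of $h$ is a defect. Then $p\sum_t\eta_{h,t}=\xi/\lambda-(d-1)p$, which is the logarithmic derivative of the edge weight $p\lambda^\xi$. It has mean zero, and it is independent of $f$ if the edge lies outside a subtree on which $f$ depends. So for local $f$,
\begin{equation}\label{eq:derivative}
\frac d{d\lambda}\mu_\lambda(f)=\frac p2\sum_{h,t}\mu_\lambda(\eta_{h,t}f).
\end{equation}
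The flips $M_{h,t}$ alone therefore give a dynamics with the right marginals. But they have length of order $1/\lambda$, which is not integrable at $0$. We replace most of them by shorter moves.

\subsection{Tripods}

Put $\ell=\lceil\lambda^{-4/5}\rceil$. Implicit constants in this subsection depend only on $d$, unless stated otherwise. For a pair $(h,t)$ with $\omega_h\neq t$, let $P_j$ be the indicator that $h_1,\dots,h_j$ are proper, with $P_0=1$. Put
\[Q_j=\lambda^{-1}P_{j-1}\1_{\{\omega_{\bar h_j}=t_j^{-1}\}},\qquad P=\frac1\ell\sum_{j=1}^\ell P_j,\qquad Q=\frac1\ell\sum_{j=1}^\ell Q_j.\]
Then $Q_j-P_j=P_{j-1}\eta_{h_j,t_j}$. Given the near side of $h$, both $P_j$ and $Q_j$ have mean $p^j$. At most one $Q_j$ is non-zero, so $Q\leq1/(\lambda\ell)$.

A \emph{triple} is an ordered triple $(h^1,h^2,h^3)$ of distinct half-edges at one vertex. Its $i$-th ray starts from $(h^i,\omega_{h^{i+1}})$, with indices modulo $3$, and defines $P^{(i)}$ and $Q^{(i)}$. Let $1\leq j_1,j_2,j_3\leq\ell$, and suppose that the first $j_i$ edges of the $i$-th ray are proper for each $i$. The corresponding \emph{tripod move} gives $h^i$ the letter of $h^{i+1}$ and flips $j_i-1$ steps of the $i$-th ray. It creates three defects, on the last edges of the three legs. Let $L_0$ be the generator that performs each tripod move at rate $\ell^{-3}$.

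After the move, the rays of the reversed triple $(h^1,h^3,h^2)$ follow the same legs, and have $Q_{j_i}\neq0$. Every configuration with this property arises exactly once. As the move multiplies the weight by $\lambda^3$, a change of variables gives
\[\mu_\lambda(L_0f)=\sum_v\mu_\lambda\Big(f\sum_{\text{triples at }v}\big(Q^{(1)}Q^{(2)}Q^{(3)}-P^{(1)}P^{(2)}P^{(3)}\big)\Big).\]
By telescoping and cyclic symmetry, the summand can be replaced by $(Q^{(1)}-P^{(1)})R$, where
\[R=Q^{(2)}Q^{(3)}+Q^{(2)}P^{(3)}+P^{(2)}P^{(3)}.\]
Collecting terms according to the end of the first leg, we get
\begin{equation}\label{eq:tripod}
\mu_\lambda(L_0f)=\sum_{h,t}\mu_\lambda(A_{h,t}\,\eta_{h,t}f).
\end{equation}
Here $\ell A_{h,t}$ is the sum of $R$ over all triples and $j\leq\ell$ for which the first ray has $P_{j-1}=1$ and $(h_j,t_j)=(h,t)$. Since we are on a tree, $A_{h,t}$ depends only on the near side of $h$. We show that it is nearly constant.

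\begin{lemma}\label{lem:concentration}
Let $\kappa=3(d-2)$ and $D_{h,t}=\1_{\{\omega_h\neq t\}}(\kappa-A_{h,t})$. Then $\mu_\lambda(|D_{h,t}|)=O(\lambda^{1/5})$.
\end{lemma}

\begin{proof}
Suppose that $\omega_h\neq t$, and trace the ray backwards from $(h,t)$. This gives a path $v_0,v_1,\dots$ starting at the vertex of $h$. Stop at $v_n$ when $n=\ell$ or the next edge is a defect. Then $\Prob(n<\ell)=O(\lambda\ell)$, and
\[A_{h,t}=\frac1\ell\sum_{i=0}^{\min(n,\ell-1)}R_i,\]
where $R_i$ is the sum of $R$ over $d-2$ triples at $v_i$. In these triples, $h^1$ points along the path towards $h$ (it is $h$ if $i=0$), $h^2$ points to $v_{i+1}$, and $h^3$ is any other half-edge.

Condition on this exploration, including all letters at $v_0,\dots,v_n$. The branches hanging off the path are independent. Let $i<n$. The third ray of a triple at $v_i$ leaves the path at $v_i$. The second ray leaves it at $v_{i+1}$, because there it follows the letter $\omega_{h^3}^{-1}$ while the path follows $\omega_{h^1}^{-1}$. So these two rays are independent, and their variables $P$ and $Q$ have means between $1-O(\lambda\ell+1/\ell)$ and $1$, and second moments $O(1/(\lambda\ell))$. Thus $R_i$ has mean $\kappa-O(\lambda\ell+1/\ell)$ and variance $O((\lambda\ell)^{-2})$. Moreover, $R_i$ and $R_{i'}$ are independent if $|i-i'|\geq2$. On the event $n=\ell$, the conditional mean of $|D_{h,t}|$ is therefore
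\[O\big(\lambda\ell+\ell^{-1}+\ell^{-1/2}(\lambda\ell)^{-1}\big)=O(\lambda^{1/5}).\]
If $n<\ell$, the extra term $R_n$ has mean $O(1/(\lambda\ell))$. Since $\lambda\ell^2\geq1$, the conditional mean of $A_{h,t}$ is $O(1)$. So this event contributes $O(\lambda\ell)=O(\lambda^{1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defects}]
Write $D^\pm_{h,t}$ for the positive and negative parts of $D_{h,t}$. Let $L_1$ be the generator that, for every $(h,t)$, performs $M_{h,t}$ at rate $D_{h,t}^+$ if $h$ is proper, and performs $M_{h,\omega_h}$ at rate $\lambda^{-1}D_{h,t}^-$ if $\omega_{\bar h}=t^{-1}$. By Lemma~\ref{lem:wolff},
\[\mu_\lambda(L_1f)=\sum_{h,t}\mu_\lambda(D_{h,t}\,\eta_{h,t}f).\]
Together with \eqref{eq:derivative} and \eqref{eq:tripod}, this shows that $L=\frac p{2\kappa}(L_0+L_1)$ satisfies $\frac d{d\lambda}\mu_\lambda(f)=\mu_\lambda(Lf)$.

We check tameness on $[a,b]$, with constants that may depend on $a$. As $\ell$ is bounded, $L_0$ and its reversal have bounded rates and finite range. An $n$-step flip has rate $O((1-a)^{n-1})$ in $L_1$. The flip and its rate are determined by the letters within bounded distance of the $n$ vertices that it changes. Its inverse is again an $n$-step flip, and the number of defects changes by at most two, so the reversed rates have the same form. In any configuration, only $O(n)$ flips of $n$ steps come within that bounded distance of a given vertex. So both sums in \eqref{eq:tame} are $O\big(\sum_nn^2(1-a)^{n-1}\big)$.

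Finally, tripod moves have size at most $3\ell$, and the random flips have expected size at most $1/\lambda$. Given the near side of $h$ with $\omega_h\neq t$, the event $\omega_{\bar h}=t^{-1}$ has probability $\lambda p$. By mass transport and Lemma~\ref{lem:concentration},
\[\mu_\lambda\Big(\sum_{m\ni o}c_m\Big)=O\big(\ell+\lambda^{1/5}\cdot\lambda^{-1}\big)=O(\lambda^{-4/5}),\]
with a constant depending only on $d$. Lemma~\ref{lem:dynamics} gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fiid}]
Under $\mu_1$ the vertices are independent, so $\mu_1$ is stably Bernoulli by Lemma~\ref{lem:absorb}. Apply Theorem~\ref{thm:defects} to consecutive powers of $1/2$ and compose. We obtain isomorphisms from one iid field to $(\mu_{2^{-j}},B)$, whose first coordinates $\phi_j$ satisfy $\dist(\phi_j,\phi_{j+1})=O(2^{-j/5})$. By the Borel--Cantelli lemma, the limit
\begin{equation}\label{eq:limit}
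\phi=\lim_{j\to\infty}\phi_j
\end{equation}
exists. It is a factor of iid, and it has no defects.
\end{proof}

\section{Exact diagrams}\label{sec:diagrams}

Let $S$ be as in Theorem~\ref{thm:diagram}. Split it into inverse-closed sets $S_0$ and $S_1$ of size at least $3$, such that if one of them has size $3$, then the other contains a self-inverse letter. This is possible. If $S$ has at least two self-inverse letters, choose $S_0$ of size $3$ so that each part contains one. Otherwise $d\geq8$, and we let $S_0$ consist of two inverse pairs.

Let $Y_i$ be the invariant $S$-diagram with all letters outside $S_i$ replaced by $*$. Let $\Pi$ be the process that records only which part each letter belongs to. It is a function of either $Y_i$, and we write it as $\Pi(Y_i)$. It is an $|S_0|$-factor, so it is stably Bernoulli by Theorem~\ref{thm:flows}.

\subsection{One half of the alphabet}

\begin{lemma}\label{lem:half}
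The processes $Y_0$ and $Y_1$ are stably Bernoulli.
\end{lemma}

\begin{proof}
We first show that the invariant oriented $2$-factor $O_n$ of $T_n$, which has one incoming and one outgoing edge at each vertex, is stably Bernoulli for $n\geq6$. We repeatedly use Theorem~\ref{thm:flows}, Lemma~\ref{lem:forest} and the uniqueness of invariant laws.

Let $n=2r$. Add to $O_n$ a balanced orientation of the remaining $(n-2)$-regular forest. The resulting process is stably isomorphic to $O_n$. It can also be built in the opposite order. Start with a balanced orientation of $T_n$, and split every vertex into the node of its outgoing half-edges and the node of its incoming ones. Then choose a perfect matching of this $r$-forest. As $r\geq3$, the process is stably Bernoulli.

Let $n\geq7$ be odd. Then $O_n$ is stably isomorphic to $O_n$ together with a perfect matching of the remaining forest. This is the same as a perfect matching of $T_n$ together with copies of $O_{n-1}$ on its complement, so it is stably Bernoulli.

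Now build $Y_i$ one generator at a time, always on the regular forest of unused edges. First place an oriented $2$-factor for each inverse pair in $S_i$. By the choice of the splitting, the forest has degree at least $6$ before each of these steps. Then place a perfect matching for each self-inverse letter, in a forest of degree at least $4$. Lemma~\ref{lem:forest} applies at every step.
\end{proof}

Let $\phi$ be the map \eqref{eq:limit} for the alphabet $S_i$, and let $H$ be the $|S_i|$-forest of the edges that $\Pi$ assigns to $S_i$. Define
\[\Phi_i(\Pi,U)=\phi^H(U_1),\]
where $U_1$ is the first layer of $U$. This is a copy of $Y_i$ with underlying partition $\Pi$. The next lemma approximates $\Phi_i$ by first coordinates of isomorphisms, which are allowed to change the partition slightly.

\begin{lemma}\label{lem:approx}
For every $\eta>0$, there is an isomorphism $\theta_i\colon(\Pi,U)\to(Y_i,B)$, with independent coordinates on each side, such that $\dist\big(Y_i,\Phi_i(\Pi,U)\big)<\eta$.
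\end{lemma}

\begin{proof}
Let $H'$ be the $|S_i|$-forest whose nodes consist of the half-edges that $\Pi^\varepsilon$ assigns to $S_i$, and whose links are all the edges with both halves in nodes. In the product formula for $Y_i^\varepsilon$, a link has weight $(1-\varepsilon)d+\varepsilon$ if its letters are inverse, and weight $\varepsilon$ otherwise. All other weights depend only on $\Pi^\varepsilon$. So given $\Pi^\varepsilon$, the process $Y_i^\varepsilon$ is $(\mu_\lambda)^{H'}$ for the alphabet $S_i$, where
\[\lambda=\frac{\varepsilon}{(1-\varepsilon)d+\varepsilon}.\]
Choose $\varepsilon$ so that $\lambda=2^{-j}$, and let $\theta_i$ be the composition of three stable isomorphisms
\[\Pi\longrightarrow\Pi^\varepsilon\longrightarrow Y_i^\varepsilon\longrightarrow Y_i.\]
The first comes from Lemma~\ref{lem:cut} and leaves the layer $U_1$ untouched. The second comes from Lemma~\ref{lem:forest} and satisfies $Y_i^\varepsilon=\phi_j^{H'}(U_1)$. The third comes from Lemmas~\ref{lem:cut} and~\ref{lem:half}.

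As $j\to\infty$, the displacements of the first and third maps tend to $0$. So does $\dist(\phi_j^{H'}(U_1),\phi^{H'}(U_1))$, by \eqref{eq:limit}, and so does $\dist(\phi^{H'}(U_1),\phi^H(U_1))$, by Lemma~\ref{lem:continuity}.
\end{proof}

\subsection{Alternating between the halves}

The remaining argument is an approximate intertwining, of the kind used for operator algebras in \cite[Section 2.3]{Rordam}. We work on the probability space of one fixed iid field. A \emph{frame of type $i$} is a triple $(Y,U,B)$ of independent factors of this field that together generate its $\sigma$-algebra. Here $Y$ has the law of $Y_i$, while $U$ and $B=(B_1,B_2,\dots)$ are iid. Frames exist by Lemma~\ref{lem:half}.

The \emph{diagram} $X$ of a frame is obtained from $Y$ by filling in the stars with $\Phi_{1-i}(\Pi(Y),U)$. It is an invariant $S$-diagram independent of $B$. We want $(X,B)$ to generate, and what is missing is $U$.

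\begin{lemma}\label{lem:frame}
Let $(Y,U,B)$ be a frame with diagram $X$. Let $\delta>0$, let $N$ be an integer, and let $\mathcal E$ be a finite set of events. Then there is a frame $(Y',U',B')$ with diagram $X'$ such that
\begin{enumerate}
\item $\dist(X,X')<\delta$, and $B'_j=B_j$ for $j\leq N$;
\item every event in $\mathcal E$ is within $\delta$ of an event determined by $(X',B')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ be the type of the frame. After increasing $N$, every event in $\mathcal E$ is within $\delta/2$ of an event determined by $U$, by $B_{\leq N}$, and by the values of $Y$ on a finite set $F$ of half-edges. Take $\theta_0$ and $\theta_1$ from Lemma~\ref{lem:approx} for a small $\eta$, and define
\[(\Pi',U')=\theta_i^{-1}(Y,B_{>N}),\qquad(Y',B'_{>N})=\theta_{1-i}(\Pi',U),\qquad B'_{\leq N}=B_{\leq N}.\]
After the first step, the processes $\Pi',U',U,B_{\leq N}$ are independent and generate. So the second step is defined, and $(Y',U',B')$ is a frame of type $1-i$. We have
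\[\dist\big(Y,\Phi_i(\Pi',U')\big)<\eta\qquad\text{and}\qquad\dist\big(Y',\Phi_{1-i}(\Pi',U)\big)<\eta.\]
In particular, $\Pi(Y)$ and $\Pi(Y')$ are within $\eta$ of $\Pi'$. The field $U'$ is independent of each of $\Pi'$ and $\Pi(Y')$, and $U$ is independent of each of $\Pi'$ and $\Pi(Y)$. The maps $\Phi_0$ and $\Phi_1$ do not depend on $\eta$. So by Lemma~\ref{lem:continuity},
\[\dist\big(Y,\Phi_i(\Pi(Y'),U')\big)\to0\qquad\text{and}\qquad\dist\big(Y',\Phi_{1-i}(\Pi(Y),U)\big)\to0\]
as $\eta\to0$. Together, these say that $\dist(X,X')\to0$.

The pair $(X',B')$ determines $(Y',B'_{>N})$, and hence it determines $U$ exactly, through $\theta_{1-i}^{-1}$. It also determines $B_{\leq N}$. Finally, the letters of $X'$ in $S_i$ reproduce $Y$ on $F$, except with probability at most $|F|\,\dist(X,X')$. This proves the second assertion for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
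Let $E_1,E_2,\dots$ be dense in the measure algebra. Using Lemma~\ref{lem:frame}, construct successive frames with diagrams $X^n$ and last coordinates $B^n$, such that $E_1,\dots,E_n$ are within $2^{-n}$ of events determined by $(X^n,B^n)$. After step $n$, choose a non-empty finite set $F_n$ of half-edges and an integer $N_n\geq n$ such that, with error $2\cdot2^{-n}$, these events are determined by $X^n$ on $F_n$ and by $B^n_{\leq N_n}$. At every later step $m$, preserve the first $N_n$ layers and require
\[\dist(X^{m-1},X^m)<2^{-m}/|F_n|.\]
Each step is subject to finitely many such conditions, so the construction can proceed.

Then $X^n$ converges almost surely to an invariant $S$-diagram $X$, and each layer of $B^n$ stabilizes, giving a field $B$. The law of $(X^n,B^n)$ does not depend on $n$, so $B$ is iid and independent of $X$. For every $n$, the events $E_1,\dots,E_n$ are within $3\cdot2^{-n}$ of events determined by $(X,B)$. Thus $(X,B)$ generates the whole $\sigma$-algebra, and the factor map onto it is an isomorphism. The assertion about graphings follows as in subsection~\ref{subsec:graphings}.
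\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oe}]
Since $2r\geq8$, Theorem~\ref{thm:diagram} applies to both groups. So both graphings are isomorphic to the Bernoulli graphing of $T_{2r}$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{question}
Does Theorem~\ref{thm:oe} hold for $r=2$ and $r=3$? Is the invariant proper edge $3$-coloring of $T_3$ stably Bernoulli?
\end{question}

Theorems~\ref{thm:flows} and~\ref{thm:defects} apply in these degrees, but the alphabet has no two disjoint inverse-closed parts with at least three letters each.

\begin{question}
Are the Bernoulli shifts of $F_r$ and $W_{2r}$ with the same finite base isometrically orbit equivalent?
\end{question}

Our isomorphisms use an unlimited supply of independent labels, so a positive answer would need control of entropy at every step.

\begin{question}
Does the balanced-orientation part of Theorem~\ref{thm:flows} extend to the graphs considered in \cite{BHT}? That is, does every non-amenable, quasi-transitive, unimodular graph with even degrees have a stably Bernoulli balanced orientation?
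\end{question}

\end{document}
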